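# Collapse of solitons in a cavity: a proof that hairy and bald black holes form

Claude

*Autonomous unpublished manuscript*

**Abstract.** Simulations of the Einstein–Maxwell–(charged-)Klein-Gordon (EMcKG) system indicate that a soliton enclosed by a mirror can collapse either to a black hole (BH) with scalar hair or to a Reissner-Nordström (RN) BH. We prove that both happen, for a massless field in spherical symmetry. We show that every evolution containing a trapped sphere relaxes to a set of static, non-extremal BHs at the threshold of superradiance, unless its conserved mass and charge are exactly those of an extremal RN BH. No smallness is assumed, and nothing is assumed about the late-time horizon. The final state is hairy if the total charge exceeds the mass. It is bald if the scalar charge times the mirror radius is at most 1/2. We then construct small, constraint-satisfying perturbations of solitons that reach each outcome. The hair formed in this way can carry a fraction of the mass arbitrarily close to one.

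## I. Introduction

An RN BH surrounded by a mirror can be superradiantly unstable to a charged scalar field. In numerical evolutions [1,2] it then approaches one of the hairy BHs constructed in [3]. The same system has horizonless solitons, some of them linearly unstable [4]. Sanchis-Gual, Degollado, Font, Herdeiro and Radu [5] evolved ten unstable solitons and obtained a hairy BH in some runs and an RN BH in others. Their evidence is numerical, and their treatment of the mirror violates the constraints. They asked what separates the two outcomes, and whether nearly all the energy can end up in the hair.

Later work mapped the stationary solutions numerically [6–8]. Hairy BHs were found only for $qr_m>1/2$, where $q$ is the scalar charge and $r_m$ the mirror radius. This value is the threshold of the near-horizon instability [6].

Rigorous results are scarcer. Growing modes and small hairy BHs have been constructed in anti-de Sitter space [9], but we know of no proof that charged hair forms. Even for a neutral scalar field, the large-data decay theorem of [10] assumes that the horizon does not become extremal, and the extremal case is posed as a question in [11].

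In this paper we shall prove the following, where $M$ and $Q_T$ are the conserved mass and charge.

1. Every collapse relaxes to static non-extremal BHs, provided we exclude $M=|Q_T|<r_m$. These BHs are hairy if $|Q_T|>M$ or $|Q_T|\ge r_m$, and bald if $qr_m\le1/2$ (Theorem 1).
2. Solitons of large central amplitude collapse under small smooth perturbations, and both outcomes occur (Theorem 2).
3. Every soliton collapses under perturbations of arbitrarily small energy. Some of the resulting BHs have almost all their mass in the hair (Theorem 3).

The proof of Theorem 1 extracts late-time limits and classifies those that do not radiate. This strategy comes from soliton resolution for wave equations [12]. The main difficulty here is to exclude hair around a horizon that becomes extremal.

Section II treats the stationary solutions. Section III sets up the evolution, introduces two perturbation schemes and proves the theorems. Section IV discusses what remains open.

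## II. Stationary solutions of the EMcKG system in a cavity

### A. The framework

With $G=c=1$, the Lagrangian is
$$16\pi\mathcal L=R-F_{\mu\nu}F^{\mu\nu}-2(D_\mu\Phi)^*D^\mu\Phi,\qquad D=\nabla-iqA,\quad q>0 .$$
The fields $\Phi$ and $A$ of [4,5] are $\sqrt2$ times ours, and their $q$ is ours divided by $\sqrt2$.

Let $r$ be the areal radius, $Q$ the enclosed charge and $N=|\nabla r|^2=1-2m/r$. The mirror imposes $\Phi=0$ at $r=r_m$. We define $Q_T$ and $M$ as the values of $Q$ and $m+Q^2/2r$ there.

A static solution has metric $-\alpha^2dt^2+ds^2+r^2d\Omega^2$, potential $A=A_0(s)dt$ and real field $\Phi=\phi(s)$. Write $'=r\,d/ds=d/d\tau$ and set
$$n=r_s,\quad \beta=\alpha'/\alpha,\quad \eta=Q/r,\quad z=A_0/\alpha,\quad \nu=qzr,$$
$$P_t=\nu^2\phi^2,\quad P_s=\phi'^2,\quad P=P_t+P_s,\quad G=-\phi\phi' .$$
The field equations are
$$\begin{gathered}n'=n\beta-P,\qquad \beta'=\eta^2+2P_t-\beta(n+\beta),\\ \eta'=P_t/z-n\eta,\qquad z'=\eta-z\beta,\\ \phi''+(n+\beta)\phi'+\nu^2\phi=0,\end{gathered}\tag{1}$$
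with the constraint
$$n^2+2n\beta+\eta^2=1+P.\tag{2}$$
In particular $G'=P_t-P_s-(n+\beta)G$.

By charge conjugation we take $A_0$ and $Q$ non-negative, and both are then non-decreasing. Integrating $(r^2\alpha_s-A_0Q)_s=A_0Q_s$ gives
$$\beta\ge z\eta,\qquad\text{and, for solitons,}\quad \beta\le2z\eta.\tag{3}$$

### B. The solitons

Solitons have $\alpha=1$, $\phi=\phi_0>0$ and $A_0=a_0>0$ at the centre. The mirror may be placed at any zero of $\phi$ reached with $n>0$.

**Lemma 1.** *Fix $\phi_0$. For $a_0$ large, the solution extends to $r=\infty$ with $n>0$ and $Q<r/2$, and $\phi$ has infinitely many zeros $r_1<r_2<\cdots$. If $r_m=r_1$, then $qr_m\to0$ and $Q_T/M\to0$ as $a_0\to\infty$. If $r_m=r_j$ and $j\to\infty$, then $Q_T-M$ grows at least like a positive power of $r_j$.*

*Proof.* Use units $qa_0=1$. On compact intervals $\eta$ and $1/z$ are $O(1/a_0)$. The solution therefore tends to the neutral one, which has $\eta=0$ and $\nu=r/\alpha$.

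For the neutral solution, $(\alpha rn)_s=\alpha$ and $m_s\ge0$ give $0<n\le1$. The function $\Xi=\phi^2+\phi'^2/\nu^2$ obeys $\Xi'=-4n\phi'^2/\nu^2$. Hence $\phi$ is bounded, the solution is global and $\tau\to\infty$.

By (2), $P\le2n\beta$, so $G^2=P_t|\Xi'|/4n\le\beta|\Xi'|/2$. Also $\beta\ge2G$, because $(\beta-2G)'=2P_s-(n+\beta)(\beta-2G)$. Thus $L=(n+\beta-G)e^{\phi^2/2}$ satisfies
$$L'=(G^2-\beta^2)e^{\phi^2/2}\le L|\Xi'|-\beta^2 .$$
So $Le^\Xi$ decreases, $\beta$ is bounded and $\int\beta^2d\tau<\infty$. Since $\beta'$ is bounded, $\beta\to0$, and (2) gives $n\to1$ and $P\to0$. Then $\nu\to\infty$ and $\phi$ oscillates. The claim about $r_1$ follows by continuity.

Now fix a small $\delta$. For large $a_0$ there is a $\tau_0$ at which $z>1$ and $\beta,P,\eta,1-n,1/\nu<\delta$. By (1) and (3), $1/\sqrt2\le z\le z(\tau_0)$ afterwards.

As long as $\beta,P,\eta,1-n\le1/4$, we have $\nu'\ge\nu/2$. Moreover $|G|\le P/2\nu$, and $I=P-2nG$ obeys
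$$I'=-2\beta P+2\eta P_t/z+2(n^2+P)G .$$
It follows that
$$-2\alpha'/\alpha-O(1/\nu)\le I'/I\le2z'/z+O(1/\nu).$$
Hence $P=O(\delta)$ and $\alpha^2P\ge c>0$. Equations (1) and (2) then give $\eta,\beta,1-n=O(\delta)$. The assumed bounds therefore persist for all $\tau$.

In this regime $I'/I$ and $z'/z$ are $O(\delta)$, and
$$(\beta-G)'=\eta^2+P-(n+\beta)(\beta-G),$$
$$\Big(\eta-\frac G{2z}\Big)'=\frac{P+O(G)}{2z}-n\Big(\eta-\frac G{2z}\Big).$$
These are damped linear equations with slowly varying sources. For large $\tau$, up to factors $1+O(\delta)$, they give $\eta=P/2z$ and $\beta=P$. Then (2) gives $2m/r=P$, so $M/Q_T=z$ to the same accuracy.

Since $\beta\ge c'/\alpha^2$, we have $\alpha\to\infty$. The equation
$$\frac{dz}{d\log\alpha}=\frac{1+O(\delta)}{2z}-z$$
then drives $z$ to within $O(\delta)$ of $1/\sqrt2$. So $Q_T-M\ge c''r_m/\alpha^2$, while $\alpha\le Cr^{O(\delta)}$. ∎

For large $\phi_0$ the core approaches Wyman's regular solution [13], in which a real massless field $\chi$ equals $t$. That solution is known to approach the self-similar one studied in [15]; see [14]. We include a short proof.

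**Lemma 2.** *In units $qa_0\phi_0=1$, as $a_0,\phi_0\to\infty$, the soliton converges smoothly on compact sets to Wyman's solution, with $\Phi-\phi_0\to-it$ in the gauge $A_0(0)=0$. Wyman's solution has $n,\beta\to1/\sqrt2$ and $P\to1/2$ as $r\to\infty$.*

*Proof.* In these units $\eta=O(1/a_0)$, $\phi'=O(1/\phi_0)$ and $\Phi=e^{-it/\phi_0}\phi$. The limit solves the equations for $n$ and $\beta$, and (2), with $\eta=0$ and $P=P_t=r^2/\alpha^2$. With $d=\beta-n$,
$$\Big(\frac{1+d^2}{P}+2\log P\Big)'=-\frac{4nd^2}{P}.$$
The forward orbit therefore stays in a compact set on which $P,n>0$. The only invariant subset of $\{d=0\}$ is the stated point, so LaSalle's principle applies. ∎

### C. The black holes

By a *static BH* we mean a solution with $n>0$ outside a non-degenerate horizon, on which $\alpha=A_0=\phi_s=0$, $\alpha_s>0$ and $|Q|<r$. The condition $A_0=0$ is the threshold of superradiance. The BH is *hairy* if $\phi\not\equiv0$, and is RN otherwise.

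**Proposition 1.** *There is no hairy static BH if $qr_m\le1/2$.*

*Proof.* By (3), $\alpha^2-A_0^2$ is non-decreasing. It is positive just outside the horizon, so $0\le z<1$. Hence $B=(\eta+\beta)/(1+z)$ satisfies $B\ge\eta$ and $B\ge\beta/2$. By (2),
$$(B+2n)^2\ge\eta^2+2n\beta+n^2\ge1 .$$
A non-trivial $\phi$ is non-zero on the horizon. The function $y=-\phi_s/\phi$ vanishes there and obeys $y_s=y^2-(2n+\beta)y/r+q^2z^2$. At a point where $y$ equals $Y=q(1+z)/2$,
$$(y-Y)_s=q^2\Big[\frac{(1+z)^2}4+z^2\Big]-\frac{q(1+z)(B+2n)}{2r}<q(1+z)\Big(q-\frac1{2r}\Big)\le0 .$$
So $y<Y$ up to the mirror, and $\phi$ cannot reach zero. ∎

## III. Time evolutions

### A. The framework

Initial data are given on a slice orthogonal to the curves of constant $r$, in the gauge $A_r=0$. The free data are smooth functions $\Phi$ and $\Pi$ vanishing at $r_m$, where $\sqrt N\,\Pi$ is the covariant derivative of $\Phi$ along the unit normal. The constraints reduce to
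$$Q_r=-qr^2\,\mathrm{Im}(\Phi^*\Pi),\qquad (rN)_r=1-\frac{Q^2}{r^2}-r^2N\big(|\Phi_r|^2+|\Pi|^2\big).\tag{4}$$
The data are *regular* if the centre is regular and $N>0$, so that no sphere is trapped. By (4), $N>0$ is automatic when $|Q|<r$.

We evolve in coordinates with metric $-4W\,du\,dv+r^2d\Omega^2$, so that $N=-r_ur_v/W$. Put $\theta=rD_v\Phi$, $\psi=D_v(r\Phi)$ and $\kappa=W_v/W$. The equations are (see [17])
$$(rr_v)_u=(rr_u)_v=-W(1-Q^2/r^2),\tag{5}$$
$$(r_u/W)_u=-r|D_u\Phi|^2/W,\qquad (r_v/W)_v=-r|D_v\Phi|^2/W,\tag{6}$$
$$\kappa_u=\frac{2W}{r^2}\Big(1-N-\frac{2Q^2}{r^2}\Big)-\frac2r\,\mathrm{Re}(\theta^*D_u\Phi),\tag{7}$$
$$Q_u=qr^2\,\mathrm{Im}(\Phi^*D_u\Phi),\quad Q_v=-qr^2\,\mathrm{Im}(\Phi^*D_v\Phi),\quad [D_u,D_v]=\frac{2iqQW}{r^2},\tag{8}$$
$$D_u\psi=Wf\Phi,\qquad rf=N-1+Q^2/r^2+iqQ.\tag{9}$$
With $\sigma=-W/r_u$, they imply
$$2m_v=|\theta|^2/\sigma+Q^2r_v/r^2.\tag{10}$$
The map $(u,v)\to(-v,-u)$, combined with charge conjugation, is a symmetry. We call it time reversal.

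The mirror is $u=v$ and the cavity is $u\ge v$. By (8), (10) and its time reverse, $Q_T$ and $M$ are conserved. So $N$ equals a constant $N_m>0$ on the mirror, and we normalise $W=r_v=-r_u=N_m$ there. This boundary condition preserves the constraints.

Solutions are $C^1$, with $r\in C^2$. In this class Picard iteration gives local existence, uniqueness and continuous dependence away from the centre. The centre will not enter our estimates.

**Theorem 1.** *Suppose that the evolution of regular data contains a trapped sphere, and exclude the case $M=|Q_T|<r_m$. Then:*

*(i) The exterior exists for all mirror time, and the radius of the event horizon increases to a limit $r_H$.*

*(ii) Every sequence of times tending to infinity has a subsequence along which the exterior converges to a static BH with mass $M$, charge $Q_T$ and horizon radius $r_H$. The metric and fields converge locally uniformly, and $|\Phi|$ and $Q$ converge uniformly up to the horizon.*

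*(iii) All these limits are hairy if $|Q_T|>M$ or $|Q_T|\ge r_m$. If $qr_m\le1/2$, the exterior converges to RN.*

The proof occupies subsections C–E. We first apply the theorem to solitons.

### B. The two schemes

In both schemes we perturb $(\Phi,\Pi)$ and solve (4) exactly. Scheme I is small in a smooth, scale-invariant norm. Scheme II is small in energy.

**Theorem 2 (scheme I).** *Fix $\epsilon>0$ and $k\in\mathbb N$. For $\phi_0$ large enough, and then $a_0$ large enough, there is a smooth perturbation supported in $0<r<r_1$ with*
$$|(r\partial_r)^i\delta\Phi|+|(r\partial_r)^i(r\,\delta\Pi)|<\epsilon\qquad(i\le k),$$
*such that the perturbed soliton is regular and forms a trapped sphere. It ends as RN if $r_m=r_1$. It ends as a hairy BH if $r_m=r_j$ with $j$ large.*

*Proof.* Write $\Phi=\phi_0-i\chi$ and use the units of Lemma 2. The equations depend smoothly on $q$ and on $q\phi_0=1/a_0$. When both vanish and $Q=0$, they describe a neutral massless field $\chi$. We first construct the perturbation in this limit.

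We use the Roberts solution [16] in the form
$$W=\tfrac12,\qquad r^2=-v(u+\delta v),\qquad \chi=\tfrac12\log\frac{-v}{u+\delta v}.$$
For $\delta=0$ it is the large-$r$ limit in Lemma 2, with data $(\chi,r\Pi_\chi,N)=(0,1,\tfrac12)$. For $\delta>0$ the sphere $(u,v)=(-1,2/(3\delta))$ is trapped.

The slice $u=-v(1-2\delta\log v)$ is orthogonal to the curves of constant $r$. The trapped sphere lies in the domain of dependence of its segment $1/2\le v\le1/\delta$. On $1/4\le v\le4/\delta$, the data and their $r\partial_r$ derivatives differ from those for $\delta=0$ by $O(\delta|\log\delta|)$.

Choose $\delta$ small and rescale the segment to a radius so large that Wyman's data are equally close to those for $\delta=0$. Replace Wyman's $(\chi,\Pi_\chi)$ by the Roberts data on the segment, and interpolate on both sides.

In the inner interpolation zone, also multiply $\Pi_\chi$ by $1+\gamma\cdot(\text{bump function})$. By (4), the value of $N$ at the start of the segment has non-zero derivative in $\gamma$. So some $\gamma=O(\delta|\log\delta|)$ gives the Roberts value. The data then agree with the Roberts data on the whole segment, and a trapped sphere forms.

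Add this fixed perturbation to the soliton. By Lemma 2 and continuous dependence on a compact domain of dependence, the trapped sphere persists for large $\phi_0$ and $a_0$. The charge changes by $O(1/a_0)$, so $|Q|<r$ and the data are regular.

If $r_m=r_1$ and $a_0$ is large, we still have $qr_m<1/2$ and $Q_T<M$. By (4), the perturbation changes $M$ by at most $O(\log r_m)$ as $r_m\to\infty$. Lemma 1 therefore gives $Q_T>M$ when $r_m=r_j$ with $j$ large. Theorem 1 applies in both cases. ∎

**Theorem 3 (scheme II).** *Every soliton has smooth regular perturbations that form a trapped sphere, with $\int r^2(|\delta\Phi_r|^2+|\delta\Pi|^2)dr$ and the changes in $M$ and $Q_T$ arbitrarily small. Nodeless solitons with $a_0<1$ and $\phi_0$ small then end as hairy BHs. The final scalar energy*
$$E_\Phi=\tfrac12\int_{r_H}^{r_m}r^2N\big(|\Phi_r|^2+|\Pi|^2\big)dr$$
*can be made an arbitrarily large fraction of $M$.*

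*Proof.* Take the collapsing neutral data just constructed and cut them off beyond the segment. Add $\delta\Phi=-i\chi(r/\lambda)$ and $\delta\Pi=-i\lambda^{-1}\Pi_\chi(r/\lambda)$ to the soliton. The energy integral and $\delta m$ are $O(\lambda)$, and $\delta Q=O(\lambda^2)$. The data are regular, because $|Q|<r$ near the centre and $N$ changes little elsewhere. In units of $\lambda$, the equations and data converge to the neutral ones as $\lambda\to0$. So a trapped sphere forms.

As $\phi_0\to0$ at fixed $a_0$, we have $\phi/\phi_0\to\sin(qa_0r)/(qa_0r)$. For $r_m=r_1$ this gives $qr_m\to\pi/a_0$, $M\to0$ and, by (4), $M/Q_T\to a_0$. So the final state is hairy if $a_0<1$.

In any final static BH,
$$2M=r_H+2E_\Phi+\int_{r_H}^{r_m}\frac{Q^2}{r^2}dr+\frac{Q_T^2}{r_m}.$$
Fix $K>2$. Since $Q$ is non-decreasing, this identity gives $Q(KM)\le\sqrt{2K}\,M$. For $r\ge KM$ we have $N\ge1-2/K$. By (4) and the Poincaré inequality on the ball,
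$$Q_T-Q(KM)\le\frac{qr_m}{\pi}\,\frac{E_\Phi}{1-2/K}.$$
Hence $E_\Phi/M\ge(1-2/K)(1-a_0\sqrt{2K})-o(1)$. Choose $K$ large, and then $a_0$, $\phi_0$ and $\lambda$ small, in that order. ∎

The conditions used in both schemes are open, so nearby data have the same fate.

### C. Late-time limits

We now prove Theorem 1. Constants $C,c>0$ may depend on the solution.

**The exterior.** This step follows the pattern of [18]. Let $(u_1,v_1)$ be a trapped sphere of radius $r_0$. By (6), its outgoing ray stays trapped and never meets the mirror. In the part of the mirror's past with $v\ge v_1$, (6) gives $r_u<0<r_v$, and hence $r\ge r_0$. There $m_u\le0\le m_v$, so $m$ and $N$ are bounded.

Consider the ingoing rays that start on the mirror. Along each, $\sigma$ decreases from 1, with $-(\log\sigma)_u=r|D_u\Phi|^2/|r_u|$. Put $\Lambda=1-\log\sigma$. The Cauchy–Schwarz inequality and (8) give
$$|\Phi|^2+|Q|\le C\Lambda,\qquad \int\sigma^{1/4}|D_u\Phi|\,du\le C,\qquad r_v=N\sigma\le C\sigma.\tag{11}$$
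By time reversal, $|r_u|\le C$.

Kommemi's extension principle [17] concerns a causal rectangle of finite volume that lies in the development, except possibly for its future vertex. If $r$ is bounded above and away from zero on it, the vertex also lies in the development. Here the volume is finite because $W\le C|r_u|$. So the boundary of the mirror's past is regular, except possibly at an endpoint of the mirror.

No such endpoint occurs at finite time. By (5), (11) and time reversal, $r_v$ and $|r_u|$ are bounded below in a strip of fixed width along the mirror, and so is $N\ge r_v$. The time reverse of (10) then bounds $\sigma$ below there, and hence bounds $\Phi$ and $Q$. The equations for $D\Phi$, and then for $\nabla\log W$, are linear with bounded coefficients. The solution therefore continues.

This proves (i). The event horizon $H$ is $u=\infty$, and $r_v\ge0$ on it.

**Uniform estimates.** Let $a=\int_u^\infty W\,du$ be the affine distance to $H$. Since $W\,du=\sigma|dr|$,
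$$a\le\sigma\,(r-r|_H),\qquad \int_u^\infty\Lambda^kW\,du\le C_k\sqrt a .\tag{12}$$
Define $h(v)\ge0$ by $h^2=(|\theta|^2/\sigma+r_v)|_H$. By (10), $\int^\infty h^2dv<\infty$.

From (5), $r_v\le C(h^2+a)$, so $|r_v\Phi|\le C\sigma^{1/4}(h+\sqrt a)$. Integrating (9) and then (7) from $H$ gives
$$|\theta|\le C\sigma^{1/4}(h+a^{1/4}),\qquad |\kappa-\kappa_H|\le C(h+a^{1/4}).\tag{13}$$
On the mirror $r_{vv}=-r_{uv}$, so (6) gives $\kappa=(|\theta|^2/r-r_{uv})/N_m$ there. Hence $|\kappa|\le C(1+h^2)$ everywhere.

**Compactness.** Use the gauge $A_u=0$, with $A_v=0$ on the mirror. Then $A_v$ is bounded. The mirror value of $\theta$ is
$$g(v)=\psi_H(v)-J(v),\qquad J=\int_v^\infty Wf\Phi\,du,\qquad |\psi_H|\le Ch .$$
By (8), (10), (11) and (13), the $v$-derivative of the integrand is at most $C(1+h^2)|r_u|$. Thus $|J|\le C$ and $|J_v|\le C(1+h^2)$. As $t\to\infty$, the translates $g(\cdot+t)$ are therefore precompact in $L^2_{\rm loc}$, and their limits are Lipschitz.

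At bounded depth $u-v$, the bound on $\kappa$ keeps $W$ and $\sigma$ away from zero. So $\Phi$ and $Q$ are bounded there. Integrated from the mirror along null rays, (5)–(9) form a Volterra system in the depth, with datum $g$. By Gronwall's inequality, convergence of $g$ implies locally uniform convergence of $r,r_u,r_v,W,Q,\Phi$. It also implies $L^2$ convergence of $D\Phi$ on null segments.

Let $X$ be the set of limits under $(u,v)\to(u+t,v+t)$ as $t\to\infty$. It is compact and translation invariant. Its elements are $C^1$ solutions on the whole half-plane $u\ge v$, with $r\ge r_H$ and $r_u<0<r_v$. They obey (11), (12) and their time reverses. For each of them,
$$r_+(v)=r(\infty,v)\quad\text{and}\quad r_-(u)=r(u,-\infty)$$
are respectively non-decreasing and non-increasing. We call the solution *non-radiating* if both are constant.

### D. Non-radiating solutions

**Proposition 2.** *A non-radiating element of $X$ is a static BH, unless $M=|Q_T|<r_m$.*

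*Proof.* Since $r\ge r_\pm$ everywhere, the two constants agree. Call them $r_*$ and put $\xi=r-r_*$. The *wedge* of a point $p$ is $\{u\ge u_p,\ v\le v_p\}$, and on it $\xi\le\xi(p)$. Define
$$b=\int_{-\infty}^vW\,dv,\qquad w=ab/W .$$
The function $w$ does not depend on the choice of null coordinates. Each estimate below has a time reverse, with $b$ in place of $a$.

*Step 1: estimates.* By (12), $rr_v$ and $\psi$ converge locally uniformly as $u\to\infty$. The limit of $rr_v$ is zero because $r_+$ is constant. Integrating (5) and using $r_v>0$ gives
$$r_v\le a/r,\qquad \int_u^\infty(1+Q^2)W\,du\le Ca.\tag{14}$$
By (6), $r$ is a concave function of $a$ on each ingoing ray. Taylor's formula gives
$$\frac{a|r_u|}{W}+\int_u^\infty\frac{ar|D_u\Phi|^2}{W}\,du=\xi.\tag{15}$$
Hence $N\le\xi/r$ and $\int_u^\infty a|D_u\Phi|\,du\le C\sqrt\xi\,a$. In particular $m\to r_*/2$ as $u\to\infty$. By (10), $\theta$ and $\psi$ then tend to zero.

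Let $\Gamma=\int_u^\infty(QW/r)\,du=O(a)$. The wave equation gives $D_u(\theta+iq\Gamma\Phi)=(iq\Gamma-r_v)D_u\Phi$. Together with (9), this yields
$$|\theta+iq\Gamma\Phi|\le C\sqrt\xi\,a,\qquad \big|\partial_v|\Phi|\big|\le Ca,\qquad |D_v\Phi|\le Ca\sup_{u'\ge u}|\Phi(u',v)|.\tag{16}$$

Equations (5) and (7) combine into
$$(\log Wr^4)_{uv}=-\frac{2W}{r^2}(1-3N)-\frac2r\,\mathrm{Re}(\theta^*D_u\Phi).\tag{17}$$
By (11) and (16), $(\log Wr^4)_v$ has a continuous limit as $u\to\infty$. Choose a new null coordinate $V(v)$ in which this limit vanishes, and choose $U(u)$ likewise. Estimates (14)–(16) keep their form. Inserting (16) and (8) into (17) gives, in the new coordinates,
$$\kappa=\frac{2a}{r_*^2}-\frac{4r_V}{r}-2\int_u^\infty\frac{\Gamma Q_u}{r^3}\,du+O(\xi a).\tag{18}$$
Integration by parts, with (14) and (15), bounds the integral by $C(1+|Q|)a$. Since $a_V=\int\kappa W\,dU$, we obtain
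$$|W_V|\le C(1+|Q|)\,aW,\qquad |(1/a)_V|\le C.\tag{19}$$

*Step 2: if $w\le\delta$ at some point, with $\delta$ small, the solution is a static BH.* Translate and rescale $U,V$ so that the point is the origin, with $W=1$ and $a=b=\ell\le\sqrt\delta$ there.

Consider the part of its wedge with $|U|,|V|\le2\ell$. There (19) and monotonicity give $a,b\le2\ell$. Then (19) and (14), with their time reverses, give $|W-1|\le C\ell^2$. Both edges have affine length $\ell$, so this part is the whole wedge.

Translate so that the horizons are $U=0$ and $V=0$, with $U<0<V$. In the original coordinates $(1+|Q|)a\le C$. So (19) shows that $W$ is bounded above and below on every wedge. Thus $a=O(U)$ and $b=O(V)$.

By (16), $\Phi$ is bounded on each wedge. Then $D_V\Phi$, $Q_V$, $r_V$ and $W_V$ are $O(U)$, and the corresponding $U$-derivatives are $O(V)$. In the gauge $A_U=0$, $A_V|_{U=0}=0$, all fields extend to both horizons with constant values.

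These characteristic data are invariant under $(U,V)\to(\lambda U,V/\lambda)$. By uniqueness, so is the solution. It is therefore static, with a bifurcate horizon on which $A_0=0$. The radial current vanishes, so $\Phi$ can be made real. The boosts act as time translations on the mirror, so $V\propto e^{\kappa_*v}$ with $\kappa_*>0$.

It remains to show that the horizon charge satisfies $|Q_*|<r_*$. From $r_V>0$ and (5), $|Q_*|\le r_*$. If equality holds, then $\xi=O(U^2V^2)$. If the horizon value $\Phi_*$ is non-zero, (8) and (16) give $|Q|-r_*\ge c|U|V$ near the horizon, and (5) makes $r_V$ negative. If $\Phi_*=0$, uniqueness makes $r$ constant. Both are impossible.

*Step 3: if $w>\delta$ everywhere, then $\Phi\to0$ as $\xi\to0$.* Suppose that $|\Phi(p)|\ge c_0>0$ at points with arbitrarily small $\xi=\xi(p)$. Choose null coordinates centred at $p$, with $W=1$ on both edges of its wedge and $a(p)=b(p)>\sqrt\delta$.

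The invariant form of (19) is $|(W/a)_v|\le C(1+|Q|)W$. On the edge $u=0$, (5) and (15) give $\int_v^0Q^2dv\le C|v|+C\xi/a$. Hence
$$1/a\le\delta^{-1/2}+C|v|+C\xi/a .$$
So $a\ge c$ on this edge for $|v|\le\sqrt\delta$. Likewise $b\ge c$ on the other edge.

Consider the square $[0,d]\times[-d,0]$, with $d$ small and fixed. As long as $1/2\le W\le2$, we have $a,b\ge c/2$. By (15), the derivative of $\Phi$ along each null segment then has $L^2$ norm $O(\sqrt\xi)$. Integrating (17) gives $\log W=O(d^2+\xi)$. So these bounds hold on the whole square, and $|\Phi|\ge c_0/2$ there. As before, $Q$ is bounded in $L^2$ on the four sides.

Put $j=\mathrm{Im}(\Phi^*D\Phi)/|\Phi|^2$. By (8),
$$(Qj_v)_u-(Qj_u)_v=2qWQ^2/r^2+2qr^2|\Phi|^2j_uj_v .$$
Integrating over the square gives $\iint WQ^2/r^2=O(\sqrt\xi)$. But (5) gives $\iint W(1-Q^2/r^2)=O(\xi)$. Their sum contradicts $\iint W\ge d^2/2$.

*Step 4: if $w>\delta$ everywhere, then $M=|Q_T|<r_m$.* Take units $r_*=1$ and return to $U,V$. For small $\xi$ we now have $|\Phi|\le1$, and the time reverse of (15) gives $r_V\le\xi a/\delta$. So (18) becomes $\kappa=(2+O(\sqrt\xi))a$. Consequently
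$$(1/a)_V=-1+O(\sqrt\xi),\qquad (W/a)_V=(1+O(\sqrt\xi))W .$$
Since $W/a\le b/\delta$ vanishes on the past horizon, the second relation gives $w=1+O(\sqrt\xi)$.

Centre the coordinates at a point $p$, with $a(p)=b(p)=1$, and put $y=1+U-V$. Let $\xi(p)\to0$. The relations above, their time reverses and $a_U=-W$ show that
$$a,b\to1/y,\qquad W\to1/y^2$$
locally uniformly on the quadrant $U\ge0\ge V$. By (8) and (15), $Q$ tends to a constant along a subsequence. By (5) this constant is $\pm1$. The limit is thus $AdS_2\times S^2$.

Let $S(p)$ be the supremum of $|\Phi|$ on the wedge of $p$, and suppose that it never vanishes. Choose points $p_i$ with $\xi(p_i)\to0$ and $|\Phi(p_i)|\ge S(p_i)/2$. Use the gauge $A_U=0$, with $A_V\to0$ on the future horizon. By (16), a subsequence of $\Phi/S(p_i)$ converges to a non-zero function $Z$ with
$$|Z|\le1,\qquad |\partial Z|\le C/y,\qquad \partial_U\Big(\partial_V-\frac{2ie}{y}\Big)Z=\frac{ie}{y^2}Z,\qquad e=\pm q.\tag{20}$$

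We show that no such $Z$ exists. Suppose that a weak solution $\tilde Z$ of the equation obeys $|\tilde Z|\le Ky^{-k}$ with $k\ge1$. Integrating from $U=\infty$ gives
$$|D_V\tilde Z|\le\frac{|e|K}{k+1}\,y^{-k-1}.$$
The integration constant vanishes because $\tilde Z\to0$. The same bound holds for $D_U\tilde Z$. Integrating once more replaces $K$ by $|e|K/(k(k+1))$. Hence $\tilde Z=0$ if $k(k+1)>|e|$.

The translation $T=\partial_U+\partial_V$ commutes with the equation. By induction $T^kZ=O(y^{-k})$, so $T^kZ=0$ for large $k$. The last non-zero $T^kZ$ is a bounded solution depending only on $y$. It solves an Euler equation with exponents
$$\tfrac12-ie\pm\sqrt{\tfrac14-e^2}.$$
Both have positive real part, so every non-zero solution is unbounded. This is a contradiction.

So $\Phi=0$ on the wedge of some $p$. By (16) and Gronwall's inequality in $v$, $\Phi=0$ for all $u\ge u_p$, up to the mirror. This region is RN with parameters $M$ and $Q_T$. As $\xi\to0$ we have $|Q|\to r_*$ and $N\to0$. Thus $M=|Q_T|=r_*<r_m$. ∎

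### E. The final state

Under the hypothesis of Theorem 1, every non-radiating element of $X$ is a static BH. We show that every element of $X$ is non-radiating.

**Redshift near a static limit.** Put $\bar\kappa(t)=\int_t^{t+1}\kappa_H\,dv$, which is bounded. Suppose that the translates by $t_i\to\infty$ converge to a static BH with constant $\kappa_*$. We claim that $\bar\kappa(t_i)\to\kappa_*>0$.

The integral of $\kappa$ over $t_i\le v\le t_i+1$ at $u=t_i+Y$ is a difference of values of $\log W$. It tends to $\kappa_*$ as $i\to\infty$ and then $Y\to\infty$. By (13), it suffices to show that $a\to0$ on this segment in the same limit.

Otherwise there are points with $r_v\to0$, $1-Q^2/r^2\ge c$ and $a\ge a_1>0$. Follow their ingoing rays while $a\ge a_1/2$. By (12), $\sigma$ is bounded below there, so $r$ and $Q$ are uniformly Hölder functions of $a$. Then (5) makes $r_v$ negative outside the horizon, which is impossible. The claim follows.

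**Redshift at all late times.** Suppose that there are arbitrarily long and late intervals on which the mean of $\bar\kappa$ is at most $o(1)$. Average the pair (translate by $t$, $\bar\kappa(t)$) over them. A subsequence converges to a probability measure on $X\times\mathbb R$, whose marginal on $X$ is translation invariant.

The increments of the bounded monotone functions $r_\pm$ have zero mean under this measure. So almost every solution is non-radiating, and hence a static BH. By the claim, the second coordinate is then positive almost surely. But its mean is non-positive, a contradiction.

It follows that $\int_{v'}^v\kappa_H\ge c(v-v')-C$ for $v\ge v'$. By (5),
$$(r/\sigma)_v=1-Q^2/r^2-\kappa\,r/\sigma .$$
So $r/\sigma$ is bounded on $H$, and $\sigma\ge c$ throughout the late exterior. Therefore $r-r|_H\le Ca$. Since $a\to0$ in the limit considered above, every static BH in $X$ has horizon radius $r_H$.

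**Conclusion.** The functions $r_\pm(0)$ are upper semicontinuous on the compact set $X$. Let $\bar r$ be the larger of their maxima. If it is attained by $r_+(0)$, that solution has $r\ge\bar r$ for $v\ge0$. A limit of its future translates has $r\ge\bar r$ everywhere, so $r_\pm\equiv\bar r$ by maximality. The case of $r_-(0)$ is the time reverse.

This limit is a static BH, so $\bar r=r_H$. Since $r\ge r_H$ on $X$, every element has $r_\pm\equiv r_H$ and is a static BH.

The bound $\sigma\ge c$ makes $|\Phi|$ and $Q$ uniformly Hölder in $r$ along ingoing rays. Their convergence is therefore uniform up to the horizon. This proves (ii).

A non-extremal RN BH inside the cavity has $|Q_T|<M$ and $|Q_T|<r_H<r_m$. This gives the first half of (iii). Proposition 1 gives the second. ∎

## IV. Discussion

The formation of hairy BHs from solitons, observed in [5], holds for exact solutions of the constraints and for all time. The frequency matching measured there also becomes exact: $\int^\infty|D_v\Phi|^2dv$ is finite on the horizon, and every limit lies at the threshold of superradiance.

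Theorem 3 answers the question of [5] about very hairy BHs affirmatively. Theorem 1 answers the question about a criterion on two explicit regions, using only $q$, $r_m$ and conserved quantities. The constant $1/2$ agrees with the threshold found in [6,8], so those results indicate that it cannot be improved.

Several questions remain open.

1. **The intermediate region.** For $qr_m>1/2$ and $|Q_T|<\min(M,r_m)$, the exterior relaxes to static BHs, but we do not decide which ones. The case $M=|Q_T|<r_m$ is not covered.
2. **Collapse along the growing mode.** Our perturbations are constructed. We have not shown that the linear instability of the particular solitons of [5] produces a trapped sphere, although Theorem 1 applies once one forms. The hairy examples of scheme I have nodes, and our nodeless hairy examples use scheme II.
3. **Uniqueness of the hairy limit.** All limits of one evolution share their mass, charge and area. We have not excluded a continuum of hairy BHs with the same three values.
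4. **Massive fields.** A mass term changes the exponents in Step 4, and a large mass allows decaying solutions in the extremal throat. A different argument is then needed.
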